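\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddb}{i\partial\bar\partial}

\title[Non-homeomorphic K\"ahler tangent cones]{Non-homeomorphic tangent cones for K\"ahler manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that the Donaldson--Sun uniqueness of tangent cones fails, even topologically, if the Ricci curvature is only bounded from below. In every complex dimension $n\geq 3$, there is a noncollapsed limit of polarized K\"ahler manifolds with two non-homeomorphic tangent cones at one point. The same happens at infinity for a complete K\"ahler metric on $\C^n$ with positive Ricci curvature and Euclidean volume growth. In fact, the cone over any klt degeneration of $\PP^{n-1}$ can occur together with $\C^n$.
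\end{abstract}
\maketitle

\section{Introduction}

In \cite{DS}, Donaldson and Sun described the tangent cones of noncollapsed limits of polarized K\"ahler--Einstein manifolds. Their theorem contains two statements:

\medskip

(I) Each tangent cone is homeomorphic to a normal affine variety.

(II) At a given point, the tangent cone does not depend on the sequence of scales.

\medskip

Liu and Sz\'ekelyhidi \cite{LS2} proved that (I) needs only a lower bound on the Ricci curvature. Under this hypothesis, the Riemannian examples in \cite{P}\cite{CC} suggest that the cone metric need not be unique. The natural form of (II) is then to ask whether the affine variety, or at least its homeomorphism type, is determined by the point. Colding and Naber \cite{CN} found a Riemannian limit space of dimension five with non-homeomorphic tangent cones. K\"ahler limits are more rigid, however: in the polarized case their singular sets are countable unions of subvarieties, see \cite{LS1} and the discussion in \cite{Na}. To our knowledge, the K\"ahler question has been open both at a point and at infinity. We answer it in the negative.

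Put $s=\log|z|^2$ on $\C^n\setminus\{0\}$. Then $\omega_{FS}=\ddb s$ is the Fubini--Study form of $\PP^{n-1}$, and $Ric(\omega_{FS})=n\omega_{FS}$. For $0<\beta<1$, let
$$\mathcal P_\beta=\{u\in C^\infty(\PP^{n-1}) : \omega_u=\omega_{FS}+\ddb u>0,\ Ric(\omega_u)>n\beta\omega_u\}.$$
Each $u\in\mathcal P_\beta$ defines a K\"ahler cone $C(u)=(\C^n,\hat\omega_u)$, where $\hat\omega_u=\beta^{-1}\ddb e^{\beta(s+u)}$. Its Ricci form is $Ric(\omega_u)-n\beta\omega_u\geq0$ and its volume ratio is $\beta^n$. Let $\mathcal C_\beta$ be the closure of $\{C(u):u\in\mathcal P_\beta\}$ in the pointed Gromov--Hausdorff topology.

By a \emph{klt degeneration} of $\PP^{n-1}$ we mean a klt variety $X_0$ which is the central fiber of a flat projective family $\mathcal X$ over a smooth pointed curve $(B,0)$. We require that $\mathcal X$ is normal, that $-K_{\mathcal X}$ is $\mathbb Q$-Cartier and relatively ample, and that $X_t\cong\PP^{n-1}$ for $t\neq0$. The hyperplane class specializes to a Weil divisor class $H$ with $nH\sim-K_{X_0}$. We set
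$$V(X_0)=\operatorname{Spec}\bigoplus_{k\geq0}H^0(X_0,kH).$$
This is a normal affine variety, and $V(\PP^{n-1})=\C^n$.

\begin{theorem}\label{thm1}
Let $n\geq2$ and $0<\beta<1$.

(a) There is a complete K\"ahler metric on $\C^n$, with positive Ricci curvature and asymptotic volume ratio $\beta^n$, whose set of tangent cones at infinity is $\mathcal C_\beta$.

(b) There are K\"ahler metrics $\omega_j\in2\pi c_1(L)$ on $\PP^n$, with $L$ fixed and $Ric(\omega_j)\geq-\omega_j$, which converge without collapsing to a compact space $Z$. The space $Z$ is smooth away from one point $p$, and its set of tangent cones at $p$ is $\mathcal C_\beta$.

(c) For every klt degeneration $X_0$ of $\PP^{n-1}$ there is $\beta(X_0)>0$ such that, for $\beta<\beta(X_0)$, one tangent cone of $Z$ at $p$ is biholomorphic to $V(X_0)$. In particular, $\mathcal C_\beta$ contains a cone homeomorphic to $V(X_0)$.
\end{theorem}

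\begin{cor}\label{cor1}
Let $n\geq3$ and let $\beta$ be small. In both (a) and (b), one tangent cone is homeomorphic to $\C^n$. Another is homeomorphic to $\C\times\{z_1^2+\dots+z_n^2=0\}$, which is not a topological manifold.
\end{cor}

\begin{cor}\label{cor2}
Let $n=3$. Given $N$, if $\beta$ is small, then the tangent cones in (a) and in (b) have at least $N$ different homeomorphism types.
\end{cor}

\begin{cor}\label{cor3}
Let $n\geq4$ and let $\beta$ be small. Then uncountably many pairwise non-isomorphic affine varieties occur as tangent cones of $Z$ at $p$.
\end{cor}

\begin{remark}
The dimension in Corollary \ref{cor1} is optimal for limit spaces: by Bru\`e--Pigati--Semola \cite{BPS}, in real dimension four all tangent cones at a point of a noncollapsed Ricci limit space are homeomorphic. Ricci flat K\"ahler metrics on $\C^n$ whose tangent cone at infinity is not a manifold were constructed in \cite{Li}\cite{CR}\cite{Sz}, but there the cone is unique. For $n=3$, the second cone in Corollary \ref{cor1} comes from $X_0=\PP(1,1,4)$, whose relation with conical K\"ahler--Einstein metrics on $\PP^2$ was observed by Li--Sun \cite{LiS}.
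\end{remark}

\begin{question}
Can one take $\beta(X_0)$ to be the greatest Ricci lower bound of $X_0$?
\end{question}

Moving slowly through a family of cross sections is the idea of \cite{CN}. Kiselman \cite{Ki} obtained a similar flexibility for tangents of plurisubharmonic functions. The metrics in \cite{CN} are not K\"ahler in general, so we move the K\"ahler potential instead. The Ricci form of a cone vanishes in the complex radial direction, and we create positivity there by a concave correction which disappears in the limit. For (c), we use Aubin's continuity equation on the fibers $X_t$, with reference forms that degenerate together with the fibers. A uniform estimate for small $\beta$ forces the cones to converge to $V(X_0)$. This estimate is Tian's $\alpha$-invariant argument \cite{T} in a family, as in \cite{SSY}\cite{DGG}. We include its proof.

\section{The proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
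We use two known results. The first is due to Bando--Mabuchi \cite{BM}, and it holds because $\PP^{n-1}$ is K\"ahler--Einstein.

\begin{prop}\label{prop1}
For each $0<\beta<1$ and each K\"ahler form $\theta\in[\omega_{FS}]$, there is a unique K\"ahler form $\omega\in[\omega_{FS}]$ with
\begin{equation}\label{aubin}
Ric(\omega)=n\beta\omega+n(1-\beta)\theta.
\end{equation}
The Green function of $\omega$, normalized to have mean zero, is bounded below by $-C(n,\beta)$.
\end{prop}

The second is due to Liu--Sz\'ekelyhidi \cite{LS1}\cite{LS2}.

\begin{prop}\label{prop2}
Let $Z$ be a noncollapsed limit of complete K\"ahler manifolds of dimension $n$ with Ricci curvature uniformly bounded below. Then each tangent cone of $Z$ is homeomorphic to a normal affine variety of dimension $n$. Its complex structure is the limiting one: if the cone is written as a limit of rescalings of the approximating manifolds, then, after passing to a subsequence, locally uniform limits of holomorphic functions are holomorphic.
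\end{prop}

The forms $\omega_u$ with $u\in\mathcal P_\beta$ are exactly the solutions of (\ref{aubin}) as $\theta$ varies. The linearized operator $\Delta_\omega+n\beta$ is invertible, because $Ric(\omega)>n\beta\omega$ gives $\lambda_1>n\beta$. Hence the solution depends smoothly on $\theta$. Since the forms $\theta$ make up a convex set, each $u\in\mathcal P_\beta$ is joined to $0$ by a smooth path in $\mathcal P_\beta$.

\medskip

We prove (a) and (b) together, starting from a $U(n)$-invariant metric. If $Q',Q''>0$ and $(Q')^{n-1}Q''=e^{nv}$, then $\ddb Q(s)$ is a K\"ahler form with
\begin{equation}\label{radial}
Ric=n(1-v')\,\omega_{FS}-nv''\,i\partial s\wedge\bar\partial s.
\end{equation}
Let $I=[a_0,\infty)$ in case (a), and $I=(-\infty,-a_0]$ in case (b). Near $I$, define
$$h(s)=\beta s+|s|^{1/2},\qquad P'=e^h,\qquad w=h+\tfrac1n\log h',$$
so that $(P')^{n-1}P''=e^{nw}$. We have $h''=-\frac14|s|^{-3/2}$ and $w''=h''+O(|s|^{-5/2})$. Fix $a_0$ so large that, on $I$,
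\begin{equation}\label{slopes}
w''<0,\qquad \beta/2<w'<h'<1.
\end{equation}
Then $\ddb P(s)$ has positive Ricci curvature on $\{s\in I\}$.

\begin{claim}\label{cl1}
For each $a\in I$, the ball $\{|z|^2\leq e^a\}$ carries a smooth K\"ahler metric with positive Ricci curvature which equals $\ddb P(s)$ near the boundary. Its diameter is at most $C(\beta)e^{h(a)/2}$.
\end{claim}
\begin{proof}
Consider the smooth functions $v$ on $(-\infty,a]$ such that $v''<0$, $v=w$ near $a$, and $v=s+c_1-c_2e^s$ with $c_2>0$ near $-\infty$. They form a convex set, and they satisfy $w'(a)\leq v'<1$. Put $J(v)=n\int_{-\infty}^ae^{nv}ds$. If $v'$ is close to $1$ except near $a$, then $J(v)$ is close to $e^{nw(a)}$. If $v'$ stays close to $w'(a)$ on a long interval, then $J(v)$ is close to $e^{nw(a)}/w'(a)$. By (\ref{slopes}), the number $e^{nh(a)}=e^{nw(a)}/h'(a)$ lies strictly between these values. So there is $v$ with $J(v)=e^{nh(a)}$.

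Define $Q$ by $(Q')^n=n\int_{-\infty}^se^{nv}$. Then $Q'=P'$ near $a$. Near the origin, $Q$ is a smooth function of $|z|^2$ with positive derivative, and the Ricci form is $nc_2\ddb|z|^2$. Elsewhere the Ricci form is positive by (\ref{radial}). Finally, $\beta/2<v'<1$ implies $\beta/2\leq Q''/Q'\leq1$. Therefore $\int_{-\infty}^a\sqrt{Q''}\,ds\leq4\beta^{-1}\sqrt{Q'(a)}$, which bounds the diameter.
\end{proof}

Next we let the cross section move.

\begin{lemma}\label{lm1}
Let $u_\tau$, $1\leq\tau\leq2$, be a smooth path in $\mathcal P_\beta$. On $\{s\in I,\ T\leq|s|\leq2T\}$, put $\tau=|s|/T$ and $\sigma=s+u_\tau$. If $T$ is large, then $\omega=\ddb P(\sigma)$ is a K\"ahler form with positive Ricci curvature.
\end{lemma}
\begin{proof}
The constants below depend on the path but not on $T$. Let $x$ denote the variable in $\PP^{n-1}$. For functions $G(s,x)$ depending on $T$, write $G\in S^{-q}$ if $|\partial_s^k\nabla_x^lG|\leq C_{k,l}T^{-q-k}$ for all $k,l$. Thus $u=u_\tau(x)\in S^0$ and $h'(\sigma)-\beta\in S^{-1/2}$. We have
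\begin{equation}\label{expand}
\ddb G=i\partial_x\bar\partial_xG+G_s\omega_{FS}+i\partial s\wedge\bar\partial_xG_s+i\partial_xG_s\wedge\bar\partial s+G_{ss}\,i\partial s\wedge\bar\partial s.
\end{equation}
Put $\eta=T^{-1/4}\omega_{FS}+T^{-7/4}i\partial s\wedge\bar\partial s$, and let $O(\eta)$ denote a real $(1,1)$-form lying between $-C\eta$ and $C\eta$. By Cauchy--Schwarz,
\begin{equation}\label{error}
\ddb G=i\partial_x\bar\partial_xG+O(\eta)\qquad\text{for }G\in S^0.
\end{equation}

Write $\omega_\tau=\omega_{u_\tau}$ and $\xi=\partial s+\partial_xu$. By (\ref{expand}),
\begin{equation}\label{metric}
\omega=e^{h(\sigma)}\big(\ddb\sigma+h'(\sigma)\,i\partial\sigma\wedge\bar\partial\sigma\big)=e^{h(\sigma)}\big(\omega_\tau+\beta\,i\xi\wedge\bar\xi+E\big),
\end{equation}
where the coefficients of $E$, with respect to $\partial s$ and local coframes on $\PP^{n-1}$, belong to $S^{-1/2}$. Hence $\omega>0$ for large $T$. Since $n\omega_{FS}^{n-1}\wedge i\partial s\wedge\bar\partial s=e^{-ns}(\ddb|z|^2)^n$, we get
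$$\omega^n=\beta\,e^{nh(\sigma)-ns+G}\,\frac{\omega_\tau^{n-1}}{\omega_{FS}^{n-1}}\,(\ddb|z|^2)^n,\qquad G\in S^{-1/2}.$$
Apply (\ref{error}) to $u$, $G$ and $\log(\omega_\tau^{n-1}/\omega_{FS}^{n-1})$. This gives
$$Ric(\omega)=Ric(\omega_\tau)-n\beta\omega_\tau+\tfrac n4|\sigma|^{-3/2}\,i\partial\sigma\wedge\bar\partial\sigma+O(\eta).$$
The path is compact, so $Ric(\omega_\tau)-n\beta\omega_\tau\geq c\,\omega_{FS}$ for some $c>0$. Also $i\partial\sigma\wedge\bar\partial\sigma\geq\frac14i\partial s\wedge\bar\partial s-C\omega_{FS}$. Thus, for some $c'>0$ and all large $T$,
$$Ric(\omega)\geq c'\big(\omega_{FS}+T^{-3/2}i\partial s\wedge\bar\partial s\big)-C\eta=(c'T^{1/4}-C)\eta>0.\qedhere$$
\end{proof}

Take a sequence in $\mathcal P_\beta$ all of whose tails are $C^\infty$-dense. Let $u^k_\tau$ be a smooth loop in $\mathcal P_\beta$ which passes through the $k$-th term and vanishes for $\tau$ near $1$ and $2$. Choose $T_1>4a_0$ and $T_{k+1}>8T_k$ so large that Lemma \ref{lm1} applies to $u^k_\tau$ with $T=T_k$. For $s\in I$, let $U_s=u^k_{|s|/T_k}$ if $T_k\leq|s|\leq2T_k$, and let $U_s=0$ otherwise. Then
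$$\omega=\ddb P(\sigma),\qquad\sigma=s+U_s,$$
is a K\"ahler metric with positive Ricci curvature on $\{s\in I\}$.

In case (a), we extend $\omega$ to $\C^n$ by Claim \ref{cl1} with $a=a_0$. In case (b), we extend $P'$ to $s\geq-a_0$ so that $P''>0$ and $P'=le^s/(1+e^s)$ for large $s$, where $l$ is a large integer. Then $\omega$ is a K\"ahler metric on $\PP^n\setminus\{p\}$, where $p$ is the origin.

The $k$-th loop is fixed before $T_k$ is chosen. So, by (\ref{metric}), we can arrange two more properties by letting $T_k$ grow fast enough.

First, $|\sigma_s-1|\leq\frac12$ and $|\sigma_{ss}|\leq1$. Then $\sigma$ increases along each ray from the origin, and $|\partial_s|^2\leq Ce^{h(\sigma)}$. Integrating along rays, we see that a point with $\sigma\leq a$, where $a\in I$, has distance at most $Ce^{h(a)/2}$ from the origin.

Second, for each fixed $R$, as $|a|\to\infty$ in $I$,
\begin{equation}\label{close}
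e^{-h(a)}\omega=(1+o(1))\,e^{-\beta a}\hat\omega_{U_a},\qquad\sigma=s+U_a+o(1)
\end{equation}
uniformly on the annulus $\{|s+U_a-a|\leq R\}$. The first relation is meant in the bi-Lipschitz sense. Indeed, suppose that $T_k/2\leq|a|\leq3T_k$ and $R\leq k$. On this annulus, $|s-a|$ is bounded in terms of $k$ and the $k$-th loop. Hence $U_s-U_a=O(T_k^{-1})$ in $C^2$, and $h(\sigma)-h(a)=\beta(\sigma-a)+O(T_k^{-1/2})$. So the errors in (\ref{close}) are less than $1/k$ if $T_k$ is large. For the remaining large values of $|a|$, we have $U_s=U_a=0$ on the annulus.

The dilation $z\mapsto e^{a/2}z$ pulls back $e^{-\beta a}\hat\omega_{U_a}$ to $\hat\omega_{U_a}$. By the first property, the region enclosed by the annulus has diameter at most $Ce^{-\beta R/4}$ for both metrics in (\ref{close}). Let $|a|\to\infty$ and then $R\to\infty$. We find that the pointed Gromov--Hausdorff distance between $e^{-h(a)}\omega$, based at the origin, and $C(U_a)$ tends to zero. So the tangent cones are the limit points of $C(U_a)$ as $|a|\to\infty$, and these form the set $\mathcal C_\beta$.

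In case (a), the widths of the annuli tend to infinity, so $\omega$ is complete. Its asymptotic volume ratio is that of $C(0)$, namely $\beta^n$. This proves (a).

In case (b), let $Z$ be the metric completion, which adds the single point $p$. Define $\omega_j$ by replacing $\omega$ on $\{s\leq-3T_j\}$ with the metric of Claim \ref{cl1}. These metrics lie in $2\pi c_1(\mathcal O(l))$. They have positive Ricci curvature on $\{s\leq-a_0\}$, and they do not depend on $j$ outside this set. The diameters of the removed and inserted balls tend to zero, so $(\PP^n,\omega_j)\to Z$. After multiplying by a fixed large integer, $Ric(\omega_j)\geq-\omega_j$. This proves (b).

\medskip

We turn to (c). Put $d=n-1$. After shrinking $B$, we may assume that $B$ is affine with trivial canonical bundle, and that $0$ is cut out by a function $t$. By Tsen's theorem, we may also assume that $\mathcal X\setminus X_0=\PP^d\times(B\setminus\{0\})$. Let $\mathcal H$ be the closure of a constant hyperplane. Since $X_0$ is irreducible and principal, $n\mathcal H\sim-K_{\mathcal X}$. Put
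$$\mathcal V=\operatorname{Spec}\bigoplus_{k\geq0}H^0(\mathcal X,k\mathcal H).$$
This is a flat family over $B$, with $V_t=\C^n$ for $t\neq0$.

By inversion of adjunction \cite[Theorem 5.50]{KM}, $\mathcal X$ is klt. So $\mathcal O(k\mathcal H)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}, and its restriction to $X_0$ is $\mathcal O(kH)$. By Kawamata--Viehweg vanishing, $H^1(\mathcal X,k\mathcal H)=0$ for $k\geq0$. Hence $V_0=V(X_0)$. Choose homogeneous generators $y_1,\dots,y_N$ of degrees $e_j\geq1$. They embed $\mathcal V$ in $\C^N\times B$.

Fix $m$ such that $-mK_{\mathcal X}$ is relatively very ample, and embed $\mathcal X$ in $\PP^M\times B$ by sections $S_0,\dots,S_M$. Regard these as functions of degree $mn$ on $\mathcal V$, and put $\rho=(\sum|S_j|^2)^{1/mn}$. From now on $|t|$ is small, and the constants do not depend on $t$. By homogeneity and compactness,
\begin{equation}\label{rho}
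C^{-1}\rho\leq\sum|y_j|^{2/e_j}\leq C\rho.
\end{equation}
For $t\neq0$, the form $\theta_t=\ddb\log\rho$ is a K\"ahler form on $X_t$ in $[\omega_{FS}]$. The sections $S_j$ also define a Hermitian metric on $-K_{X_t}$, that is, a volume form $\mu_t$, with $Ric(\mu_t)=n\theta_t$. Near regular points of $X_0$, both $\theta_t$ and $\mu_t$ converge smoothly as $t\to0$. In particular, $\mu_t(X_t)\geq C^{-1}$.

\begin{lemma}\label{lm2}
There are $\alpha,C>0$ such that $\int_{X_t}e^{-\alpha\varphi}\mu_t\leq C$ for all small $t\neq0$ and all smooth $\varphi$ with $\theta_t+\ddb\varphi\geq0$ and $\sup\varphi=0$.
\end{lemma}
\begin{proof}
A general linear projection gives finite maps $\pi_t:X_t\to\PP^d$ of fixed degree. Let $\vartheta$ be $\frac1{mn}$ times the Fubini--Study form of the target, and put $\nu_t=\pi_t^*\vartheta^d$. We first show that, for some $\alpha_0>0$,
\begin{equation}\label{skoda}
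\int_{X_t}e^{-\alpha_0\varphi}\nu_t\leq C.
\end{equation}
The form $\theta_t-\pi_t^*\vartheta$ has a uniformly bounded potential. So we may assume instead that $\pi_t^*\vartheta+\ddb\varphi\geq0$ and $\sup\varphi=0$.

Let $\Sigma=\pi_0(\operatorname{Sing}X_0)$. Each point of $\PP^d$ is the center of a small linear disc whose boundary avoids $\Sigma$. By compactness, we may assume that $\vartheta$ has uniformly bounded potentials on these discs, and that their boundaries lie in a fixed compact set $K\subset\PP^d\setminus\Sigma$ with nonempty interior. Take the disc through the image of a maximum point of $\varphi$, and apply the maximum principle on its preimage. We find that $\varphi\geq-C$ at some point of $\pi_t^{-1}(K)$.

The regular part of $X_0$ is connected. Hence the sets $\pi_t^{-1}(K)$ lie well inside domains which converge smoothly to a relatively compact connected domain of $X_0^{reg}$. Since $\varphi\leq0$, the sub-mean value inequality along chains of balls bounds the $L^1$ norm of $\varphi$ on $\pi_t^{-1}(K)$. Let $\psi$ be the sum of $\varphi$ over the fibers of $\pi_t$. It is $(\deg\pi_t)\vartheta$-plurisubharmonic, and the $L^1$ bound gives $\sup\psi\geq-C$. By \cite{T}, $\int_{\PP^d}e^{-\alpha_0\psi}\vartheta^d\leq C$ for some $\alpha_0>0$. Since $\varphi\geq\psi\circ\pi_t$, this proves (\ref{skoda}).

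Write $\mu_t=f\nu_t$. Next we show that, for some $\epsilon>0$,
\begin{equation}\label{Lp}
\int_{X_t}f^{1+\epsilon}\nu_t=\int_{X_t}f^\epsilon\mu_t\leq C.
\end{equation}
Let $\mathcal D$ be the ramification divisor of the projection $\mathcal X\to\PP^d\times B$ near $X_0$. It does not contain $X_0$, and $m\mathcal D$ is Cartier. If $g$ is a local equation of $m\mathcal D$, then $f$ is comparable to $|g|^{-2/m}$. For small rational $\epsilon>0$, the pair $(X_0,\epsilon\mathcal D|_{X_0})$ is klt. By inversion of adjunction, $(\mathcal X,X_0+\epsilon\mathcal D)$ is plt near $X_0$.

On a log resolution, cover the central fiber by finitely many polydiscs in which $t=\prod_{j=0}^d\zeta_j^{k_j}$, and in which
$$f^\epsilon\mu_t\wedge\frac{i\,dt\wedge d\bar t}{|t|^2}\quad\text{is comparable to}\quad\prod_{j=0}^d|\zeta_j|^{2b_j-2}\,i\,d\zeta_j\wedge d\bar\zeta_j.$$
The $b_j$ are log discrepancies. They are positive, except that $b_j=0$ for the strict transform of $X_0$. So we can number the coordinates in such a way that $k_0>0$, $b_0\geq0$ and $b_1,\dots,b_d>0$. On $X_t$ we then have
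$$f^\epsilon\mu_t\leq C\prod_{j=1}^d|\zeta_j|^{2b_j-2}\,i\,d\zeta_j\wedge d\bar\zeta_j,$$
and the map $(\zeta_1,\dots,\zeta_d)$ is at most $k_0$ to one. This proves (\ref{Lp}). The lemma follows from H\"older's inequality, with $\alpha=\alpha_0\epsilon/(1+\epsilon)$.
\end{proof}

Set $\beta(X_0)=\min(1,\alpha/n)$, and fix $\beta<\beta(X_0)$. Let $\omega_t=\theta_t+\ddb\varphi_t$, with $\sup\varphi_t=0$, be the solution of (\ref{aubin}) for $\theta=\theta_t$. Then
$$\omega_t^d=c_te^{-n\beta\varphi_t}\mu_t.$$
Since $\varphi_t\leq0$ and $\mu_t(X_t)\geq C^{-1}$, we have $c_t\leq C$. Since $n\beta<\alpha$, Lemma \ref{lm2} gives $\int|\varphi_t|\,\omega_t^d\leq C$. Also $\Delta_{\omega_t}\varphi_t\leq d$. By the bound on the Green function in Proposition \ref{prop1},
\begin{equation}\label{C0}
-C\leq\varphi_t\leq0.
\end{equation}

The function $u_t=\log(\rho/|z|^2)+\varphi_t$ belongs to $\mathcal P_\beta$. We regard $\hat\omega_t=\hat\omega_{u_t}$ as a cone metric on $V_t\subset\C^N$, and write $r$ for the distance to the vertex. Its volume form is
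\begin{equation}\label{vol}
\hat\omega_t^n=n\beta\,c_t\,\rho^{n\beta}\,\mu_t\wedge i\partial\log\rho\wedge\bar\partial\log\rho.
\end{equation}
By (\ref{rho}) and (\ref{C0}),
\begin{equation}\label{proper}
C^{-1}r^{2/\beta}\leq\sum|y_j|^{2/e_j}\leq Cr^{2/\beta}.
\end{equation}
The cone has nonnegative Ricci curvature, so the Cheng--Yau estimate \cite{CY} gives $|\nabla y_j|\leq Cr^{e_j/\beta-1}$. Thus the functions $y_j$ are uniformly Lipschitz on bounded sets.

By Gromov's compactness theorem, there are $t_i\to0$ such that $C(u_{t_i})$ converges to some $Y\in\mathcal C_\beta$, and $(y_1,\dots,y_N)$ converges to a continuous map $F:Y\to V_0$. By (\ref{proper}), $F$ is proper. It is also surjective, since by flatness each point of $V_0$ is a limit of points of $V_{t_i}$.

\begin{claim}\label{cl2}
If $y\in V_0\setminus\{0\}$ lies over a regular point of $X_0$, then $F^{-1}(y)$ is a single point.
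\end{claim}
\begin{proof}
Near $y$, the varieties $V_t$ are submanifolds of $\C^N$ which converge smoothly to $V_0$. The gradient estimate gives $\hat\omega_t\geq C^{-1}\omega_{\C^N}|_{V_t}$ there. By (\ref{vol}), the volume form of $\hat\omega_t$ is bounded above. Hence $\hat\omega_t\leq C\omega_{\C^N}|_{V_t}$ near $y$. So if two sequences of points of $V_{t_i}$ converge to $y$ in $\C^N$, then their distance in $C(u_{t_i})$ tends to zero.
\end{proof}

By (\ref{close}) and the density of the loops, for each $i$ there is a linear dilation which maps the annulus $\{1/i\leq r\leq i\}$ of $C(u_{t_i})$ into a rescaling of $Z\setminus\{p\}$, with bi-Lipschitz constant at most $1+1/i$. The scale can be taken arbitrarily small. Along these scales, $Y$ is the tangent cone of $Z$ at $p$. Each annulus is also contained in $(\PP^n,\omega_j)$ for large $j$, and the dilations are holomorphic. By Proposition \ref{prop2}, $Y$ is a normal affine variety, and $F$ is holomorphic away from the vertex. By normality, $F$ is holomorphic everywhere.

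The fibers of $F$ are compact analytic subsets of an affine variety, so $F$ is finite. By Claim \ref{cl2}, it has degree one. Since $V_0$ is normal, $F$ is a biholomorphism. This proves (c).
\end{proof}

\medskip

Proof of Corollary \ref{cor1}:

Let $f(z_1,\dots,z_n)$ define a smooth hypersurface of degree $e$ in $\PP^{n-1}$, where $2\leq e<n$. Consider
$$\mathcal X=\{f(z_1,\dots,z_n)=tz_0\}\subset\PP(e,1,\dots,1)\times\C.$$
For $t\neq0$, the fiber is $\PP^{n-1}$. The only singularity of $\mathcal X$ is the quotient $\C^n/\mathbb Z_e$, and $-K_{\mathcal X}=\mathcal O(n)$. The only singularity of $X_0$ is $\{f=0\}/\mathbb Z_e$, which is klt because $e<n$. So $X_0$ is a klt degeneration. The ring $\C[z_0,\dots,z_n]/(f)$ is normal, and $\C^*$ acts freely on its spectrum outside a set of codimension at least two. Therefore
\begin{equation}\label{hyp}
V(X_0)=\C\times\{f=0\}.
\end{equation}

Take $f=z_1^2+\dots+z_n^2$. By Theorem \ref{thm1}, for small $\beta$ the set $\mathcal C_\beta$ contains a cone homeomorphic to $V=\C\times\{f=0\}$. It also contains $C(0)$, which is homeomorphic to $\C^n$. The link $\Lambda$ of $\{f=0\}$ is the unit tangent bundle of $S^{n-1}$, so $H_{n-2}(\Lambda;\mathbb Z)$ is $\mathbb Z$ or $\mathbb Z_2$. Thus $H_{n+1}(V,V\setminus\{0\};\mathbb Z)\cong H_{n-2}(\Lambda;\mathbb Z)\neq0$. Since $n+1<2n$, the space $V$ is not a manifold.

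\medskip
\medskip

Proof of Corollary \ref{cor2}:

Let $a,b,c$ be positive integers with $a^2+b^2+c^2=3abc$. They are pairwise coprime, and there are infinitely many such triples. By Hacking--Prokhorov \cite{HP}, $X_0=\PP(a^2,b^2,c^2)$ has a $\mathbb Q$-Gorenstein smoothing to $\PP^2$, so it is a klt degeneration. Its class group is $\mathbb Z$ and $-K_{X_0}=\mathcal O(3abc)$. Hence $H=\mathcal O(abc)$, and $V=V(X_0)$ is the quotient of $\C^3$ by $\mathbb Z_{abc}$ acting with weights $(a^2,b^2,c^2)$.

This action is free away from the coordinate axes. At nonzero points of the axes, the stabilizers have orders $a$, $b$ and $c$, and they act freely on the normal spheres. So for $y\neq0$, the group $H_4(V,V\setminus\{y\};\mathbb Z)$ is $\mathbb Z_a$, $\mathbb Z_b$ or $\mathbb Z_c$ on the images of the axes, and it is zero elsewhere. Thus $\max(a,b,c)$ is the largest order of this group which occurs at infinitely many points. It is therefore a topological invariant of $V$. Choose $N$ triples with different maxima, and take $\beta$ smaller than the corresponding numbers $\beta(X_0)$.

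\medskip
\medskip

Proof of Corollary \ref{cor3}:

Since $n\geq4$, (\ref{hyp}) applies to every smooth cubic $f$. There are uncountably many such cubics up to projective equivalence. So there is an integer $k$ such that $\beta(X_0)>1/k$ for uncountably many inequivalent cubics. If $\beta\leq1/k$, all the corresponding varieties $\C\times\{f=0\}$ are tangent cones at $p$.

The algebraic tangent cone of $\C\times\{f=0\}$ at any of its singular points is the variety itself. Hence a biholomorphism between two of these varieties induces a linear isomorphism between them. This isomorphism preserves the singular line. Dividing by that line, we obtain a projective equivalence of the two cubics. So inequivalent cubics give non-isomorphic tangent cones.

\end{document}
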